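\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[top=3cm, bottom=2cm, left=1.5cm, right=1.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{\textsc{#1}}\par\smallskip}

\title{Potential theory and hitting probabilities for Lorentz gases without periodicity}
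\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the planar Lorentz gas with finite horizon, with scatterers of bounded geometry placed in an arbitrary way. We prove that it has a potential kernel, and that this kernel, corrected by a bounded diagonal matrix, gives the hitting probabilities between any number of targets. The relative error decays polynomially with the distance between the targets and does not depend on their number. For every such gas we also obtain the tail of return times, the Darling--Kac law, and a limit theorem with Green-Kubo variance for observables with null integral. The main tool is a balayage identity in which one induces on a subspace instead of a subset.
\end{abstract}

\maketitle

The hitting probabilities of a recurrent random walk on $\Z^2$ are computed by solving the Poisson equation. Let $\Psi$ be a finite set of targets, and $P_\Psi$ the transition matrix of the walk observed on $\Psi$. Then, as quadratic forms on functions with zero sum,
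\begin{equation*}
(I-P_\Psi)^{-1}=\Gamma_{|\Psi},
\end{equation*}
where $\Gamma$ is the potential kernel of the walk~\cite{Spitzer}.

\smallskip

P\`ene and Thomine~\cite{PT} proposed to carry this theory over to chaotic deterministic systems, with the Lorentz gas as a leading example. They proved a balayage identity for transfer operators. They also isolated the difficulty: the induced operator does not preserve the functions which are constant on each target, so that $P_\Psi$ cannot be read off from $\Gamma$. For $\Z^d$-extensions of Gibbs-Markov maps, they had treated two distant targets~\cite{PT17}, and Thomine~\cite{Thomine} later found the first order asymptotics for a fixed number of distant targets. For the periodic Lorentz gas, return and occupation times were described by Dolgopyat, Sz\'asz and Varj\'u~\cite{DSV}, and observables with null integral in~\cite{PT21}. These works use periodicity through the Fourier transform. For general arrangements of scatterers, the known results are qualitative and assume recurrence: ergodicity~\cite{Lenci03} and the K-property~\cite{CL}. See~\cite{DL} for a recent survey.

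\smallskip

In this article, we solve the problem of hitting probabilities for the planar Lorentz gas with finite horizon, with no assumption on the arrangement of the scatterers. We only require the geometric bounds of Subsection~\ref{subsec:Setting}, which involve one parameter $R_0$. The scatterers are grouped into \emph{sites} of bounded diameter; a site may be a single scatterer. Let $T$ be the collision map and $\mu$ its invariant measure. Let $M_x$ be the set of collisions on the site $x$, and $X_n$ the site of the $n$-th collision. Put
\begin{equation*}
m(x):=\mu(M_x),\qquad \Pbb_x:=\mu(\,\cdot\,|M_x),\qquad p_n(x,y):=\frac{\Pbb_x(X_n=y)}{m(y)}.
\end{equation*}
For a finite set $\Psi$ of sites, let $\tau_\Psi:=\inf\{n\geq1: X_n\in\Psi\}$ and, for $x,y\in\Psi$,
\begin{equation*}
P_\Psi(x,y):=\Pbb_x(\tau_\Psi<\infty,\ X_{\tau_\Psi}=y),\qquad N_\Psi:=m\,(I-P_\Psi).
\end{equation*}
A real function on the sites is \emph{neutral} if it has finite support and zero sum.

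\begin{theorem}\label{thm:Main}
There are constants $C,\alpha>0$, depending only on $R_0$, such that the following holds for every table.
\begin{itemize}
\item[(a)] For each neutral $f$, the series
\begin{equation*}
\Gamma(f,f):=\sum_{n\geq0}\Big(\sum_{x,y}f(x)f(y)p_n(x,y)\Big)
\end{equation*}
converges absolutely. For each site $x$, the following limit exists and is bounded by $C$:
\begin{equation*}
r(x):=\lim_{z\uparrow1}\Big[\frac{1}{m(x)\big(1-\Ebb_x(z^{\tau_{\{x\}}})\big)}-\sum_{n\geq0}z^np_n(x,x)\Big].
\end{equation*}
\item[(b)] For each finite non-empty $\Psi$, the matrix $P_\Psi$ is stochastic, and $N_\Psi$ is symmetric with kernel the constants. For each neutral $f$ supported on $\Psi$,
\begin{equation*}
C^{-1}\Gamma(f,f)\leq\langle f,N_\Psi^{-1}f\rangle\leq C\,\Gamma(f,f).
\end{equation*}
\item[(c)] If moreover the sites of $\Psi$ are at mutual distances at least $d\geq1$, then
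\begin{equation}\label{eq:Main}
\Big|\langle f,N_\Psi^{-1}f\rangle-\Gamma(f,f)-\sum_{x\in\Psi}r(x)f(x)^2\Big|\leq Cd^{-\alpha}\,\Gamma(f,f).
\end{equation}
\end{itemize}
\end{theorem}

The main statement is~(c). It determines the whole matrix $P_\Psi$ with a polynomially small relative error, uniformly in the number and the positions of the targets. For a Markov chain, $r$ would vanish by the renewal identity; here it is a correction of relative order at most $1/\log d$, which accounts for the memory of the billiard. To our knowledge, (c) is new even for periodic gases, where it becomes explicit (Subsection~\ref{subsec:Periodic}). Part~(b) includes the recurrence of the gas. We cannot quote this (see~\cite[Remark~4.5]{CL}), so we prove it along the way.

\smallskip

The same method gives limit laws which hold for every table. We write $S_nf:=\sum_{k<n}f(X_k)$, and identify a function $f$ on the sites with the observable $f(X_0)$.

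\begin{theorem}\label{thm:Laws}
Fix a table and a site $x$, and let $\mathfrak a_n:=\sum_{k<n}p_k(x,x)$. Then $\mathfrak a_n\asymp\log n$, and
\begin{equation*}
\Pbb_x(\tau_{\{x\}}>n)\sim\frac1{m(x)\,\mathfrak a_n}.
\end{equation*}
Let $f,g$ be finitely supported real functions on the sites, with $\int f\dd\mu=0$ and $g\geq0$. Then Green-Kubo's series $\sigma^2_{GK}(f):=\int f^2\dd\mu+2\sum_{n\geq1}\int f\cdot f\circ T^n\dd\mu$ converges absolutely and, in distribution under $\Pbb_x$,
\begin{equation*}
\Big(\frac{S_ng}{\mathfrak a_n},\frac{S_nf}{\sqrt{\mathfrak a_n}}\Big)\longrightarrow\Big(\Ecal\int g\dd\mu,\ \sigma_{GK}(f)\sqrt{\Ecal}\,\mathcal N\Big),
\end{equation*}
where $\Ecal$ is standard exponential, $\mathcal N$ is standard Gaussian, and they are independent.
\end{theorem}

Our approach is to induce on the subspace of functions which are constant on each site. The algebra is that of the projection method of Zwanzig and Mori~\cite{Zwanzig,Mori}, and of the first return amplitudes of a unitary operator~\cite{BGVW}. We prove that the resulting memory kernel decays faster than any power and is uniformly elliptic, for every table and every set of targets. The billiard is thus described exactly by an operator in divergence form on the graph of sites. Its coefficients need not be positive. In dimension two, Widman's hole-filling argument~\cite{Widman} gives regularity without a maximum principle, as for the complex operators of~\cite{AMT}. One step uses compactness, so the constants are not effective.

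\smallskip

Section~\ref{sec:Billiard} contains all the billiard geometry. The balayage identity and the two estimates on the memory kernel are in Section~\ref{sec:Induction}. We construct the potential kernel in Section~\ref{sec:Potential}, and prove Theorem~\ref{thm:Main} in Section~\ref{sec:Hitting}. Section~\ref{sec:Laws} contains the proof of Theorem~\ref{thm:Laws} and the application to periodic gases.

\section{Past and future in a dispersing billiard}\label{sec:Billiard}

\subsection{Setting}\label{subsec:Setting}

Fix $R_0\geq1$. A \emph{table} is a family of convex scatterers in $\R^2$ such that:
\begin{itemize}
\item[(T1)] the curvature of their boundaries lies in $[R_0^{-1},R_0]$, and its derivative is bounded by $R_0$ and $R_0$-Lipschitz;
\item[(T2)] distinct scatterers are at distance at least $R_0^{-1}$;
\item[(T3)] each segment of length $R_0$ contains the centre of a disc of radius $R_0^{-1}$ included in a scatterer.
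\end{itemize}
The scatterers are partitioned into sites of diameter at most $2R_0$. Unless stated otherwise, the constants $C,c>0$ and $\theta\in(0,1)$ depend only on $R_0$, and may change from line to line.

\smallskip

We mark a point in each site, and use these points to measure distances. Let $B(x,R)$ be the set of sites within distance $R$ of $x$. Two sites are joined by an edge if their distance is at most $10R_0$. We write $\nabla a$ for the differences of a function $a$ along the edges, and $\langle\cdot,\cdot\rangle$ for the \emph{bilinear} pairing of functions on sites or on edges.

This graph has bounded degree and is quasi-isometric to the plane. Hence the usual Poincar\'e inequalities hold on discs and annuli. For $R\geq2$, there is also a logarithmic cutoff $\chi_{x,R}$ with
\begin{equation}\label{eq:Cutoff}
0\leq\chi_{x,R}\leq\one_{B(x,R)},\qquad\chi_{x,R}(x)=1,\qquad\|\nabla\chi_{x,R}\|^2\leq C/\log R.
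\end{equation}

The map $T$ acts on the set $M$ of outgoing unit vectors at the boundaries, and preserves $\dd\mu=\cos\varphi\dd r\dd\varphi$. We have $c\leq m\leq C$ and $|X_{n+1}-X_n|\leq C$. For a set $S$ of sites, let $M_S:=\bigcup_{x\in S}M_x$. Let $I_n$ be the scatterer of the $n$-th collision, and
\begin{equation*}
\Pcal:=\sigma(I_n:n\leq0),\qquad\Fcal:=\sigma(I_n:n\geq0),\qquad\Fcal_1:=\sigma(I_n:n\geq1).
\end{equation*}
On $L^2(\mu)$ we use the operators
\begin{equation*}
UF:=F\circ T,\qquad E^-:=\Ebb(\,\cdot\,|\Pcal),\qquad\Pi:=\Ebb(\,\cdot\,|X_0),\qquad Q:=I-\Pi.
\end{equation*}
The symbol $\|\cdot\|$ denotes the norm of $L^2(\mu)$ or of $\ell^2$. These are equivalent for functions on the sites.

\subsection{Classical estimates}

We use the homogeneous stable and unstable manifolds, or H-manifolds, of~\cite[Chapter~5]{CM}. The symbols $I_n$ are constant on stable H-manifolds for $n\geq0$, and on unstable ones for $n\leq0$. Let $r^s(\xi)$ and $r^u(\xi)$ be the distances from $\xi\in M$ to the nearest end of its H-manifolds. An \emph{unstable curve} is a curve of bounded curvature, tangent to the unstable cones and contained in one homogeneity strip. We need the following facts.
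\begin{itemize}
\item[(B1)] The stable and unstable cones may be taken constant and transversal in the coordinates $(r,\varphi)$. The H-manifolds have curvature at most $C$.
\item[(B2)] On each unstable curve, the set $\{r^s<\eps\}$ has length at most $C\eps$. Moreover, $\mu(M_x\cap\{\min(r^s,r^u)<\eps\})\leq C\eps$.
\item[(B3)] The conditional measure $\nu_W$ of $\mu$ on an unstable H-manifold $W$ has a density whose logarithm is $\frac13$-H\"older with constant $C$. The holonomy along stable H-manifolds between two unstable curves is absolutely continuous. Its Jacobian satisfies $|\log J|\leq C(\gamma+\delta^{1/3})$, where $\delta$ is the distance between a point and its image, and $\gamma$ the angle between the curves at these points.
\item[(B4)] (Growth lemma.) The measure $T^N_*\nu_W$ is a convex combination of measures $\nu_{W'}$. Those with $|W'|<\delta$ have total weight at most $C\delta(1+\theta^N/|W|)$.
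\item[(B5)] A function which is measurable modulo $\mu$ both for $\Pcal$ and for $\Fcal$ is a function of $I_0$.
\end{itemize}
The estimates (B1)--(B4) are proved in~\cite[Chapters~4 and~5]{CM} for tables on a torus. Their proofs follow the images of one or two curves and use only the bounds (T1)--(T3), so they apply in the plane with constants depending only on $R_0$. For this uniformity, see~\cite{SYZ}; for non-periodic tables, see also~\cite{Lenci03,CL}.

Fact (B5) follows from the local ergodic theorem for non-periodic tables~\cite[Theorem~4.3]{Lenci03}, which does not require recurrence (see~\cite[Section~2]{Lenci06}). This theorem says that, near any point outside a countable set, almost any two points are joined by a chain of stable and unstable manifolds with vertices in a prescribed set of full measure.

\subsection{Loss of memory}

The first lemma uses a finite difference version of the monotone form $\dd q\cdot\dd v$ of~\cite{Wojtkowski}.

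\begin{lemma}\label{lem:Coding}
If $\xi,\xi'\in M$ have the same symbols $I_j$ for $|j|\leq n$, then $\operatorname{dist}(\xi,\xi')\leq C\theta^n$.
\end{lemma}

\begin{proof}
Let $q_j$ be the $j$-th collision point of $\xi$, $v_j$ the outgoing velocity, $\nu_j$ the outer normal, and $c_j:=v_j\cdot\nu_j$. Primes refer to $\xi'$. Put
\begin{equation*}
d_j:=q_j'-q_j,\quad e_j:=v_j'-v_j,\quad\gamma_j:=c_j+c_j',\quad\Phi_j:=d_j\cdot e_j,\quad\epsilon_j:=|e_j|^2+\gamma_j|d_j|^2.
\end{equation*}
If $t,t'$ are the lengths of the flights, then $(d_{j+1}-d_j)\cdot e_j=(t+t')|e_j|^2/2$. Since $v_j-v_{j-1}=2c_j\nu_j$, convexity gives $d_j\cdot(e_j-e_{j-1})\geq c\gamma_j|d_j|^2$. So, for $|j|\leq n$, the sequence $\Phi$ is bounded and nondecreasing, with $\Phi_{j+1}-\Phi_{j-1}\geq c\epsilon_j$. We claim that, for some integer $J$ depending only on $R_0$,
\begin{equation}\label{eq:Coding}
|\Phi_j|+\operatorname{dist}(T^j\xi,T^j\xi')^6\leq C(\epsilon_j+\dots+\epsilon_{j+J}).
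\end{equation}

Let $C_1$ be large, and suppose first that $|d_j|\leq C_1(|e_j|+\gamma_j)$. The component of $d_j$ orthogonal to $v_j$ is $O(|d_j|(\gamma_j+|d_j|))$, and $|e_j\cdot v_j|=|e_j|^2/2$. Hence $|\Phi_j|\leq C\epsilon_j$. Also $|d_j|^3\leq C\epsilon_j^{1/2}$, and~\eqref{eq:Coding} follows.

Otherwise, note that $\nu_j$ and $\nu_j'$ are within $O(|e_j|+\gamma_j)$ of $\pm v_j^\perp$. As $C_1$ is large, the two signs are opposite. The trajectories then graze opposite sides of the scatterer, so $|d_j\cdot v_j^\perp|\geq c$. If $\epsilon_j,\dots,\epsilon_{j+J}$ were all very small, this separation would persist for $J$ flights, and $\gamma_j,\dots,\gamma_{j+J}$ would be very small. The trajectory of $\xi$ would be almost straight during these flights, which contradicts (T3) for large $J$. So the right hand side of~\eqref{eq:Coding} is bounded below, and the claim holds.

In particular $|\Phi_j|\leq C(\Phi_{j+J+1}-\Phi_{j-1})$. Positive values of $\Phi$ therefore grow exponentially in the future, and negative values in the past. Thus $\Phi_{J+1}\leq C\theta^n$ and $\Phi_{-1}\geq-C\theta^n$. We conclude by~\eqref{eq:Coding} with $j=0$.
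\end{proof}

The next proof uses rectangles in the manner of~\cite{BSC}.

\begin{lemma}\label{lem:Memory}
For each bounded $\Fcal$-measurable $F$, each site $x$ and each $N\geq0$,
\begin{equation*}
\big\|E^-F-\Ebb(F|I_{-N},\dots,I_0)\big\|_{L^2(M_x)}\leq C\theta^N\|F\|_{L^\infty(M_x)}.
\end{equation*}
\end{lemma}

\begin{proof}
It is enough to bound the $L^1$ norm, when $|F|\leq1$ and $N=2n$ is large. Let $Z$ be an atom of $\sigma(I_{-n},\dots,I_n)$. Its diameter is at most $\delta:=C\theta^n$. Let $Z'$ be the set of points of $Z$ where $r^s,r^u\geq\sqrt\delta$. For $\xi,\xi'\in Z'$, the stable H-manifold of $\xi$ crosses the unstable H-manifold of $\xi'$. The crossing point has the future of $\xi$ and the past of $\xi'$, so it lies in $Z$. These points form a rectangle $R$, with $Z'\subset R\subset Z$.

Two unstable fibres of $R$ are disjoint curves of bounded curvature, which are $O(\delta)$-close at $R$ and extend by $\sqrt\delta/2$ on each side. Their angle at $R$ is thus $O(\sqrt\delta)$. By (B3), $\mu_{|R}$ is a product measure up to a factor $1+O(\delta^{1/3})$.

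Let $G$ be $\Pcal$-measurable and supported on $M_x$, with $|G|\leq1$. On $R$, the function $U^nF$ depends only on the stable fibre, and $U^nG$ only on the unstable fibre. Their covariance under $\mu(\,\cdot\,|Z)$ is therefore at most $C\delta^{1/3}+C\mu(Z\setminus Z')/\mu(Z)$. Multiply by $\mu(Z)$ and sum over the atoms within distance $Cn$ of $x$. By (B2),
\begin{equation*}
\Big|\int G\cdot\big(F-\Ebb(F|I_{-N},\dots,I_0)\big)\dd\mu\Big|\leq Cn^2\delta^{1/3}.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:Growth}
There are $\eps_0>0$ and sets $Z_N$, with $\mu(Z_N\cap M_x)\leq C\theta^N$ for all $x$, with the following property. If $B\in\Fcal$ satisfies $\mu(B\cap M_x)\leq\eps_0$ for all $x$, and $\psi\geq0$ is $\Pcal$-measurable, then
\begin{equation*}
\int\psi\cdot U^N\one_B\dd\mu\leq\frac12\int\psi\dd\mu+\int_{Z_N}\psi\dd\mu.
\end{equation*}
\end{lemma}

\begin{proof}
Let $Z_N$ be the union of the unstable H-manifolds shorter than $\theta^N$, with $\theta$ as in (B4). Its measure is bounded by (B2). We must show that $\nu_W(T^{-N}B)\leq1/2$ when $|W|\geq\theta^N$. By (B4), there is $\delta>0$ such that the curves shorter than $\delta$ carry at most $1/4$ of $T^N_*\nu_W$. It remains to see that $\nu_{W'}(B)\leq1/4$ when $|W'|\geq\delta$.

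Suppose not. By (B2) and (B3), if $\delta'$ is small enough in terms of $\delta$, the points of $W'\cap B$ with $r^s\geq\delta'$ have length at least $c\delta$. Their stable H-manifolds lie in $B$. Apply (B3) to the translates of $W'$ in the $r$ direction, and then Fubini's theorem. We find that these manifolds cover a set whose area, and hence whose measure, is bounded below in terms of $\delta$. This is impossible if $\eps_0$ is small.
\end{proof}

\subsection{A uniform Hopf argument}

The last lemma says that a function of the past which is close to a function of the future is almost locally constant.

\begin{lemma}\label{lem:Hopf}
For each small $\eps>0$ there is $C_\eps$, depending only on $\eps$ and $R_0$, with the following property. Let $h,F\in L^2(\mu)$ be measurable for $\Pcal$ and $\Fcal_1$ respectively. Then there is $B\in\Fcal$, with $\mu(B\cap M_x)\leq\eps$ for all $x$, such that
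\begin{equation*}
\|(F-\Pi h)\one_{B^c}\|+\|\nabla\Pi h\|\leq C_\eps\|h-F\|+C\sqrt\eps\,\|Qh\|.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $h$ and $F$ are real.

\step{The exact case}

We first show that a function $h$ which is measurable for both $\Pcal$ and $\Fcal_1$ is constant. By (B5) applied to $h$ and to $h\circ T^{-1}$, it is a function of $I_0$ and also a function of $I_1$. Extend it along free flights to the unit tangent bundle of the billiard domain, a connected manifold of dimension three. It is almost everywhere constant near each vector whose forward or backward ray first meets a scatterer transversally. The other vectors lie on bitangent segments. They form a locally finite union of curves, which cannot disconnect this manifold. So $h$ is constant.

\step{Compactness}

We claim that for each $\eps'>0$ there are $\delta\leq1$ and $R\geq10R_0$ with the following property. If $h$ and $F$ are bounded by $1$ and $\|h-F\|_{L^1(M_{B(x,R)})}\leq\delta$, then $F$ is within $\eps'$ of a constant in $L^1(M_{B(x,10R_0)})$.

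Otherwise, take counterexamples $h_j,F_j$ with $R=j$ and $\delta=1/j$, on tables translated so that $x$ is at the origin. Along a subsequence, these tables converge locally in the $\mathcal C^3$ topology to a table. Identify the phase spaces by means of the direction of the normal. At almost every point, each symbol $I_k$ is then eventually equal to its value for the limit table.

We have $h_j-E^-F_j\to0$ in $L^1_{\rm loc}$. By Lemma~\ref{lem:Memory}, $h_j$ is thus locally approximated, uniformly for large $j$, by functions of $I_{-N},\dots,I_0$ bounded by $1$. Locally, these symbols take finitely many values. By a diagonal extraction, $h_j$ converges in $L^1_{\rm loc}$ to a function which is $\Pcal$-measurable for the limit table. The time reversed argument shows that a subsequence of $F_j$ converges to an $\Fcal_1$-measurable function. The two limits coincide, so they are constant. This is a contradiction.

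\step{Truncation}

In the general case, let $\kappa(x)$ be a median of $F$ on $M_x$, and $t(x):=\delta^{-1}\|h-F\|_{L^1(M_{B(x,R)})}$. Apply the claim to $(h-\kappa(x))/t(x)$ and $(F-\kappa(x))/t(x)$, truncated to $[-1,1]$. If $t(x)=0$, use instead positive numbers decreasing to $0$. The second function has median $0$ on $M_x$, so the constant given by the claim is $O(\eps')$. For $\eps'$ small, the set
\begin{equation*}
B_x:=M_{B(x,10R_0)}\cap\{|F-\kappa(x)|>t(x)\}
\end{equation*}
therefore has measure at most $\eps$.

For $y\in B(x,10R_0)$, integrate $\Pi h-\kappa(x)=(h-F)+(F-\kappa(x))-Qh$ over $M_y\setminus B_x$. Since $Qh$ has null integral on $M_y$,
\begin{equation*}
|\Pi h(y)-\kappa(x)|\leq Ct(x)+C\sqrt\eps\,\|Qh\|_{L^2(M_y)}.
\end{equation*}
Take $B:=\bigcup_x(B_x\cap M_x)$. The lemma follows by squaring and summing, as $\sum_xt(x)^2\leq C_\eps\|h-F\|^2$.
\end{proof}

\section{Induction on a subspace}\label{sec:Induction}

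\subsection{A balayage identity}

A \emph{weight} is a complex function $w$ on the sites with $|w|\leq1$. Multiplication by $w$ commutes with $\Pi$ and $E^-$. Define operators on functions on the sites by
\begin{equation*}
K_n^w:=\Pi U(wQU)^{n-1}\Pi,\qquad K^w(z):=\sum_{n\geq1}z^nK_n^w.
\end{equation*}
We replace the superscript $w$ by $\Psi$ when $w=\one_{\Psi^c}$, by $x$ when $\Psi=\{x\}$, and omit it when $w=1$.

\begin{lemma}\label{lem:Balayage}
Let $|z|<1$ and $u\in L^2(\mu)$. If $Qu=zwQUu$, then $z\Pi Uu=K^w(z)\Pi u$.
\end{lemma}

\begin{proof}
We have $u=\Pi u+zwQUu$, whence $u=\sum_{n\geq0}(zwQU)^n\Pi u$. Apply $z\Pi U$.
\end{proof}

\begin{remark}[Subsets and subspaces]
Take $w=1$. If $(I-zU)u=g$ and $\Pi g=g$, the lemma gives $(I-K(z))\Pi u=g$. With the transfer operator in place of $U$, the multiplication by an indicator function in place of $\Pi$, and $z=1$, this is the balayage identity of~\cite[Proposition~0.1]{PT}.
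\end{remark}

Let $k_n^w(x,y)$ be the matrix of $mK_n^w$. It vanishes if $|x-y|>Cn$, and depends only on the values of $w$ in $B(x,Cn)$. It is symmetric, because the involution $\varphi\mapsto-\varphi$ conjugates $U$ to its transpose $U^{-1}$ and commutes with $\Pi$ and $w$. Since $QU\one=0$, its row sums are $m(x)$ for $n=1$, and $0$ for $n\geq2$.

\subsection{Decay of the memory kernel}

\begin{proposition}\label{prop:Decay}
For each weight $w$ and each site $y$, let $F_n:=(wQU)^n\one_{M_y}$ and $h_n:=E^-F_n$. Then
\begin{equation*}
\|F_n\|_\infty\leq C(n+1),\qquad\|h_n\|\leq Ce^{-cn^{1/3}},\qquad|k_n^w(x,y)|\leq Ce^{-cn^{1/3}}.
\end{equation*}
\end{proposition}

\begin{proof}
The function $F_n$ is $\Fcal$-measurable and supported on $M_{B(y,Cn)}$, and $\|F_n\|\leq C$. Hence $|\Pi UF_n|\leq C$, which gives the first bound. Since $E^-UE^-=E^-U$, we have $h_{n+1}=wQE^-Uh_n$ and $k_{n+1}^w(x,y)=\int_{M_x}Uh_n\dd\mu$. So it remains to prove the second bound.

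\step{Dissipation}

Write $w=|w|\zeta$ with $|\zeta|=1$. The operator $|w|QE^-$ is self-adjoint, with spectrum in $[0,1]$. As $(1-s)^2\leq1-s^2$ on this interval,
\begin{equation*}
\|\zeta Uh_n-h_{n+1}\|^2\leq\|h_n\|^2-\|h_{n+1}\|^2.
\end{equation*}
Fix a large $n_0$. Let $N:=\lceil n_0^{1/3}\rceil$ and $n\leq n_0-2N$, and put $\eta^2:=\|h_n\|^2-\|h_{n+2N}\|^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Dissipation}
\|(\zeta U)^{k-j}h_j-h_k\|\leq\sqrt{2N}\,\eta\qquad(n\leq j\leq k\leq n+2N).
\end{equation}
Below, $t$ denotes a quantity of the form $Cn_0^C\theta^N$.

\step{Contraction}

By Lemma~\ref{lem:Memory}, $h_n$ is within distance $t$ of a function $G$ of $I_{-N+1},\dots,I_0$. Put
\begin{equation*}
h:=\zeta^{-1}h_{n+N},\qquad F:=\zeta^{-1}(\zeta U)^NG,\qquad\beta:=\sqrt{2N}\,\eta+t.
\end{equation*}
Then $h$ is $\Pcal$-measurable, $F$ is $\Fcal_1$-measurable, $\Pi h=0$, and $\|h-F\|\leq\beta$ by~\eqref{eq:Dissipation}. For $\eps\leq\eps_0$, Lemma~\ref{lem:Hopf} gives a set $B$ with
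\begin{equation*}
\|F\one_{B^c}\|\leq C_\eps\beta+C\sqrt\eps\,\|h_n\|.
\end{equation*}
Lemma~\ref{lem:Growth}, with $\psi=|h_{n+2N}|^2$, gives
\begin{equation*}
\|h_{n+2N}\|^2\leq2\,\|h_{n+2N}\cdot U^N\one_{B^c}\|^2+t^2.
\end{equation*}
By~\eqref{eq:Dissipation}, $|h_{n+2N}|$ is within distance $2\beta$ of $U^N|F|$. Hence $\|h_{n+2N}\|\leq C_\eps\beta+C\sqrt\eps\,\|h_n\|$. Fixing $\eps$ small enough, we get
\begin{equation*}
\|h_{n+2N}\|^2\leq\tfrac12\|h_n\|^2+CN\big(\|h_n\|^2-\|h_{n+2N}\|^2\big)+t^2.
\end{equation*}
Thus $\|h_{n+2N}\|^2\leq(1-c/N)\|h_n\|^2+t^2$. Iterating $\lfloor n_0/2N\rfloor$ times from $n=0$ yields $\|h_{n_0}\|^2\leq Ce^{-cn_0/N^2}+CNt^2$, as required.
\end{proof}

\subsection{Ellipticity}

For each pair of sites, choose a path of at most $C|x-y|$ edges from $x$ to $y$. Let $\gamma_{xy}$ be its signed indicator function, so that $\langle\gamma_{xy},\nabla a\rangle=a(y)-a(x)$. Define symmetric kernels on the edges by
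\begin{equation*}
A_n^w:=\frac12\sum_{x,y}k_n^w(x,y)\,\gamma_{xy}\otimes\gamma_{xy},\qquad A^w(z):=\sum_{n\geq1}z^nA_n^w.
\end{equation*}
By the symmetry and the row sums of $k_n^w$,
\begin{equation}\label{eq:Divergence}
m\big(I-K^w(z)\big)=(1-z)m+L^w(z),\qquad L^w(z):=\nabla^*A^w(z)\nabla.
\end{equation}
When $z=1$, we simply write $A^w$ and $L^w$.

The entry $A_n^w(e,e')$ is $O(e^{-cn^{1/3}})$, vanishes if $|e-e'|>Cn$, and depends only on the values of $w$ within distance $Cn$ of $e$. This has three consequences, valid for all $k$ and $|z|\leq1$.
\begin{itemize}
\item[(A1)] The entries of $A^w(z)$ and of its first two derivatives in $z$ are at most $C_k(1+|e-e'|)^{-k}$.
\item[(A2)] If $w=w'$ within distance $\rho$ of $e$, then $|A^w(z)-A^{w'}(z)|(e,e')\leq C_k(1+\rho+|e-e'|)^{-k}$.
\item[(A3)] If the sites of $\Psi$ are at mutual distances at least $d$, then $A^\Psi-A-\sum_{x\in\Psi}(A^x-A)$ has norm at most $C_kd^{-k}$ on $\ell^2$.
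\end{itemize}
For (A3), note that the terms with $n\leq cd$ cancel exactly, since each of their entries sees at most one target.

\begin{proposition}\label{prop:Ellipticity}
For each set $\Psi$ of sites, each $|z|\leq1$ and each $a\in\ell^2$,
\begin{equation*}
\operatorname{Re}\,\langle\bar a,m(I-K^\Psi(z))a\rangle\geq c\,\|\nabla a\|^2.
\end{equation*}
\end{proposition}

\begin{proof}
The left hand side is harmonic in $z$, and continuous on the closed disc. So we may assume that $|z|=1$, and that $a$ has finite support. Let $w:=\one_{\Psi^c}$ and $h_n:=E^-(wQU)^na$. For $n\geq1$, the operator $(wQU)^n$ annihilates constants. On $M_x$, therefore,
\begin{equation*}
(wQU)^na=\sum_{y\in B(x,Cn)}(a(y)-a(x))\,(wQU)^n\one_{M_y}.
\end{equation*}
By Proposition~\ref{prop:Decay} and Lemma~\ref{lem:Memory}, for $n\geq1$,
\begin{equation*}
\|h_n\|\leq Ce^{-cn^{1/3}}\|\nabla a\|,\qquad\|h_n-\Ebb(h_n|I_{-N+1},\dots,I_0)\|\leq Cn^C\theta^N\|\nabla a\|.
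\end{equation*}
Hence $H:=\sum_{n\geq0}z^nh_n$ converges in $L^2(\mu)$, with $\Pi H=a$ and $\|QH\|\leq C\|\nabla a\|$. Moreover, $H$ is within distance $t_N\|\nabla a\|$ of a function $G$ of $I_{-N+1},\dots,I_0$, where $t_N\to0$ and $t_N$ depends only on $N$ and $R_0$.

We have $QH=zwQE^-UH$ and $K^\Psi(z)a=z\Pi UH$. As $w^2=w$, the first identity shows that $QH$ is orthogonal to $H-zUH$. Since $zU$ is unitary,
\begin{equation*}
\Delta^2:=\|H-zUH\|^2=2\operatorname{Re}\int\bar H\,(H-zUH)\dd\mu=2\operatorname{Re}\,\langle\bar a,m(I-K^\Psi(z))a\rangle.
\end{equation*}
The function $F:=z^NU^NG$ is $\Fcal_1$-measurable, and $\|H-F\|\leq N\Delta+t_N\|\nabla a\|$. By Lemma~\ref{lem:Hopf},
\begin{equation*}
\|\nabla a\|\leq C_\eps\big(N\Delta+t_N\|\nabla a\|\big)+C\sqrt\eps\,\|\nabla a\|.
\end{equation*}
Choose $\eps$ small, then $N$ large. We get $\|\nabla a\|\leq C\Delta$.
\end{proof}

From now on, $\lambda:=1-z$. Since $|\langle\bar a,L^\Psi(z)a\rangle|\leq C\|\nabla a\|^2$, the proposition implies, for $|z|\leq1$,
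\begin{equation}\label{eq:Coercive}
c\big(|\lambda|\|a\|^2+\|\nabla a\|^2\big)\leq\big|\langle\bar a,(\lambda m+L^\Psi(z))a\rangle\big|\leq C\big(|\lambda|\|a\|^2+\|\nabla a\|^2\big).
\end{equation}
For real $z$, this form is real, symmetric and non-negative. For $|z|<1$, the Lax--Milgram lemma allows us to define
\begin{equation*}
G_z^\Psi:=\big(\lambda m+L^\Psi(z)\big)^{-1}=:\sum_{n\geq0}z^np_n^\Psi.
\end{equation*}
The matrices $p_n^\Psi(x,y)$ are symmetric, and vanish if $|x-y|>Cn$. For $\Psi=\emptyset$, they are the matrices $p_n$ of the introduction: apply Lemma~\ref{lem:Balayage} to $u=(I-zU)^{-1}\one_{M_y}/m(y)$.

\subsection{An exact formula for hitting probabilities}

Let $\Psi$ be finite and non-empty, and $0<z<1$. Let $\tau^0:=\inf\{n\geq0:X_n\in\Psi\}$, with the convention $z^\infty=0$. For $x,y\in\Psi$, put
\begin{equation*}
P_\Psi(z)(x,y):=\Ebb_x\big(z^{\tau_\Psi}\one_{\{X_{\tau_\Psi}=y\}}\big),\qquad N_\Psi(z):=m\,(I-P_\Psi(z)).
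\end{equation*}
Functions on $\Psi$ are extended by $0$.

\begin{proposition}\label{prop:Exact}
For each $b:\Psi\to\R$ and each site $y$,
\begin{equation*}
\Ebb_y\big(z^{\tau^0}b(X_{\tau^0})\big)=\big(G_z^\Psi N_\Psi(z)b\big)(y).
\end{equation*}
In particular, $N_\Psi(z)$ is the inverse of the restriction of $G_z^\Psi$ to $\Psi\times\Psi$.
\end{proposition}

\begin{proof}
The function $u:=z^{\tau^0}b(X_{\tau^0})$ is in $L^2(\mu)$. It equals $b$ on $M_\Psi$, and $zUu$ elsewhere. So $Qu=z\one_{\Psi^c}QUu$, and Lemma~\ref{lem:Balayage} gives $K^\Psi(z)\Pi u=z\Pi Uu$. The right hand side equals $\Pi u$ outside $\Psi$, and $P_\Psi(z)b$ on $\Psi$. Hence $m(I-K^\Psi(z))\Pi u=N_\Psi(z)b$.
\end{proof}

\section{The potential kernel}\label{sec:Potential}

In this section $\Psi$ is an arbitrary set of sites, possibly empty. We drop it from the notation. The constants do not depend on it.

\subsection{Interior regularity}

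For a function $v$ on the sites with bounded gradient, let
\begin{equation*}
E_{x,R}(v):=\sum_e\Big(1+\frac{|e-x|}R\Big)^{-4}|\nabla v(e)|^2.
\end{equation*}

\begin{lemma}\label{lem:HoleFilling}
There is $\alpha\in(0,1/2)$, depending only on $R_0$, such that for $1\leq\rho\leq R$,
\begin{equation*}
E_{x,\rho}(v)\leq C\Big(\frac\rho R\Big)^{2\alpha}\Big(E_{x,R}(v)+R^2\|Lv\|^2_{\ell^2(B(x,R))}\Big).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $v$ is real. Let $S$ be the last bracket, and $D(\rho)$ the sum of $|\nabla v|^2$ over the edges in $B(x,\rho)$. For $\rho\geq R/5$, we have $D(\rho)\leq C(\rho/R)^4S$.

Let $\rho_0$ be a large constant, and $\rho_0\leq\rho\leq R/5$. Choose a cutoff $\chi$ equal to $1$ on $B(x,2\rho)$ and to $0$ outside $B(x,3\rho)$, with $|\nabla\chi|\leq C/\rho$. Let $\bar v$ be the mean of $v$ on the annulus in between, and $\phi:=\chi(v-\bar v)$. By ellipticity,
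\begin{equation*}
c\|\nabla\phi\|^2\leq\langle\phi,Lv\rangle+\langle\nabla\phi,A(\nabla\phi-\nabla v)\rangle.
\end{equation*}
The first term is at most $C\rho\|\nabla\phi\|\,\|Lv\|_{\ell^2(B(x,R))}$. The field $\nabla\phi-\nabla v$ vanishes on the edges in $B(x,2\rho)$. On the other edges in $B(x,5\rho)$, its squared norm is at most $C(D(5\rho)-D(\rho))$, by Poincar\'e's inequality on the annulus. On the remaining edges it equals $-\nabla v$. These are at distance at least $\rho$ from the support of $\nabla\phi$, so we use (A1). Altogether,
\begin{equation*}
D(\rho)\leq\|\nabla\phi\|^2\leq C\big(D(5\rho)-D(\rho)\big)+C\Big(\frac\rho R\Big)^2S+\frac C\rho\sum_{j\geq1}5^{-6j}D(5^j\rho).
\end{equation*}
Moving $CD(\rho)$ to the left, we may replace the first term on the right by $\theta D(5\rho)$, with $\theta<1$.

Let $Y$ be the larger of $S$ and $\sup_{\rho_0\leq\rho\leq R}(R/\rho)^{2\alpha}D(\rho)$. Then $D(5^j\rho)\leq C5^{4j}(\rho/R)^{2\alpha}Y$ for all $j$, and therefore
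\begin{equation*}
Y\leq(\theta5^{2\alpha}+C/\rho_0)Y+CS.
\end{equation*}
For $\alpha$ small and $\rho_0$ large, this gives $Y\leq CS$. Hence $D(\rho)\leq C(\rho/R)^{2\alpha}S$ for $1\leq\rho\leq R$. To bound $E_{x,\rho}(v)$, sum this estimate over dyadic shells up to the radius $R$. The edges beyond contribute at most $C(\rho/R)^4S$.
\end{proof}

By Poincar\'e's inequality, the means of $v$ on $B(x,\rho)$ and $B(x,2\rho)$ differ by at most $CE_{x,\rho}(v)^{1/2}$. Summing over dyadic scales, we get, for $v\in\ell^2$ and $|x-x'|\leq R$,
\begin{equation}\label{eq:Morrey}
\begin{split}
|v(x)|&\leq C\big(R^{-1}\|v\|+\|\nabla v\|+R\|Lv\|\big),\\
|v(x)-v(x')|&\leq C\big(|x-x'|/R\big)^\alpha\big(\|\nabla v\|+R\|Lv\|\big).
\end{split}
\end{equation}

\subsection{Transition probabilities}

\begin{proposition}\label{prop:Heat}
For all sites $x,x',y$ and all $n\geq0$,
\begin{equation*}
|p_n(x,y)|\leq\frac C{n+1},\qquad|p_n(x,y)-p_n(x',y)|\leq\frac{C|x-x'|^\alpha}{(n+1)^{1+\alpha/2}}.
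\end{equation*}
\end{proposition}

\begin{proof}
Let $|z|<1$ and $v=G_zh$, with $\|h\|=1$. By~\eqref{eq:Coercive}, $\|v\|\leq C|\lambda|^{-1}$ and $\|\nabla v\|\leq C|\lambda|^{-1/2}$. By (A1), $Lv=h-\lambda mv+(L-L(z))v$ has norm at most $C$. Apply~\eqref{eq:Morrey} with $R=2|\lambda|^{-1/2}$. Since $G_z$ is symmetric, duality gives
\begin{equation*}
\|G_z\delta_x\|\leq C|\lambda|^{-1/2},\qquad\|G_z(\delta_x-\delta_{x'})\|\leq C|x-x'|^\alpha|\lambda|^{(\alpha-1)/2}.
\end{equation*}
When $|x-x'|>R$, the second bound follows from the first.

Let $\Lambda(z):=m-\partial_zL(z)$. This operator and its derivative are bounded, and
\begin{equation*}
\partial_z^2G_z=2G_z\Lambda G_z\Lambda G_z+G_z(\partial_z\Lambda)G_z.
\end{equation*}
Hence
\begin{equation*}
|\partial_z^2G_z(x,y)|\leq C|\lambda|^{-2},\qquad|\partial_z^2G_z(x,y)-\partial_z^2G_z(x',y)|\leq C|x-x'|^\alpha|\lambda|^{-2+\alpha/2}.
\end{equation*}
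Cauchy's formula on the circle $|z|=1-1/n$ gives the result for $n\geq2$. The cases $n\leq1$ are immediate.
\end{proof}

\subsection{Solutions of the Poisson equation}

In the rest of the article, $z$ is real and tends to $1$ from below. By Proposition~\ref{prop:Heat}, the series
\begin{equation*}
a_y:=\sum_{n\geq0}\big(p_n(\cdot,y)-p_n(y,y)\big),\qquad v_f:=\sum_{n\geq0}p_nf\quad(f\text{ neutral})
\end{equation*}
converge absolutely at each site. We put $\Gamma(f,f):=\langle f,v_f\rangle=\lim\langle f,G_zf\rangle$.

\begin{corollary}\label{cor:Potential}
The following properties hold.
\begin{itemize}
\item[(i)] $G_z(y,y)\asymp\log(1/\lambda)$ for $\lambda\leq1/2$. If $z=1-1/n$, then $G_z(y,y)=\sum_{k<n}p_k(y,y)+O(1)$.
\item[(ii)] $|\nabla a_y|\leq C$ and $|\nabla G_z\delta_y-\nabla a_y|\leq C\lambda^{\alpha/2}$ on every edge. Moreover, $La_y=\delta_y$ and $Lv_f=f$.
\item[(iii)] $E_{y,R}(a_y)\leq C\log(2R)$ for $R\geq1$, and $\|\nabla v_f\|^2\leq C\,\Gamma(f,f)$.
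\item[(iv)] If the sites of the support of $f$ are at mutual distances at least $d\geq1$, then $\Gamma(f,f)\geq c\log(2d)\,\|f\|^2$.
\end{itemize}
\end{corollary}

\begin{proof}
By~\eqref{eq:Coercive}, for all finitely supported real $f$ and $\phi$,
\begin{equation}\label{eq:Variational}
\langle f,G_zf\rangle\geq2\langle f,\phi\rangle-C\big(\lambda\|\phi\|^2+\|\nabla\phi\|^2\big).
\end{equation}
For small $\lambda$, the lower bound in (i) follows by taking for $\phi$ a multiple of $\chi_{y,R}$, with $R=\lambda^{-1/4}$; for the other values, take a multiple of $\delta_y$. The rest of (i) follows from the first bound of Proposition~\ref{prop:Heat}.

The gradient estimates in (ii) follow from the second bound, since $\sum_{n\geq1}(1-z^n)n^{-1-\alpha/2}\leq C\lambda^{\alpha/2}$. We can then pass to the limit in $(\lambda m+L(z))G_z\delta_y=\delta_y$, because $\lambda G_z(x,y)\to0$. This gives the two Poisson equations.

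By~\eqref{eq:Coercive}, $\|\nabla G_zf\|^2\leq C\langle f,G_zf\rangle$. Fatou's lemma gives the bound on $v_f$. With $f=\delta_y$, we get $E_{y,R}(a_y)\leq C\log(1/\lambda)+CR^2\lambda^\alpha$, and we choose $\lambda=(2R)^{-2/\alpha}$.

For (iv), let $\lambda\to0$ in~\eqref{eq:Variational}. Take for $\phi$ a multiple of $\sum_xf(x)\chi_{x,d/3}$ if $d$ is large, and a multiple of $f$ otherwise.
\end{proof}

\section{Hitting probabilities}\label{sec:Hitting}

We now restore the superscripts. Thus $\Gamma$, $a_y$ and $v_f$ refer to the empty set, $\Gamma^\Psi$ and $v_f^\Psi$ to the set $\Psi$, and $a_x^x$ is the potential kernel with pole at $x$ for the set $\{x\}$.

\subsection{Several targets}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We treat the three parts in turn.

\step{The correction $r$}

The series $\Gamma(f,f)$ converges absolutely by Proposition~\ref{prop:Heat}. By Proposition~\ref{prop:Exact},
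\begin{equation}\label{eq:Renewal}
G_z^x(x,x)=\frac1{m(x)\big(1-\Ebb_x(z^{\tau_{\{x\}}})\big)}.
\end{equation}
The resolvent identity reads
\begin{equation}\label{eq:Resolvent}
\langle f,G_z^\Psi f\rangle-\langle f,G_zf\rangle=-\big\langle\nabla G_z^\Psi f,\,(A^\Psi(z)-A(z))\nabla G_zf\big\rangle.
\end{equation}
For finite $\Psi$, the entries of $A^\Psi(z)-A(z)$ are summable, uniformly in $z$, by (A2). So Corollary~\ref{cor:Potential}~(ii) allows us to pass to the limit in the right hand side. With $\Psi=\{x\}$ and $f=\delta_x$, we find that $r(x)$ exists, and
\begin{equation}\label{eq:r}
r(x)=-\langle\nabla a_x^x,(A^x-A)\nabla a_x\rangle=O(1).
\end{equation}
This proves (a).

\step{Comparison}

By Corollary~\ref{cor:Potential}~(i), the quantity~\eqref{eq:Renewal} tends to infinity. Hence $\tau_{\{x\}}<\infty$ almost surely under $\Pbb_x$, and every $P_\Psi$ is stochastic. The matrix $N_\Psi=\lim N_\Psi(z)$ is symmetric by Proposition~\ref{prop:Exact}, and annihilates constants.

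Let $f$ be neutral and supported on $\Psi$. Passing to the limit in $N_\Psi(z)(G_z^\Psi f)_{|\Psi}=f$, we get $N_\Psi(v_f^\Psi)_{|\Psi}=f$. So the range of $N_\Psi$ consists of all such $f$, its kernel is reduced to the constants, and
\begin{equation*}
\langle f,N_\Psi^{-1}f\rangle=\Gamma^\Psi(f,f).
\end{equation*}
By~\eqref{eq:Coercive}, the positive forms $\lambda m+L^\Psi(z)$ and $\lambda m+L(z)$ are uniformly comparable, and so are their inverses. Hence $\Gamma^\Psi(f,f)\asymp\Gamma(f,f)$. This proves (b).

\step{Distant targets}

For bounded $d$, Equation~\eqref{eq:Main} follows from (a), (b) and Corollary~\ref{cor:Potential}~(iv). So let $d$ be large. Write $v:=v_f$, $v':=v_f^\Psi$ and $R:=d/2$. By Corollary~\ref{cor:Potential}~(iii) and~(iv),
\begin{equation}\label{eq:Energies}
\|\nabla v\|^2+\|\nabla v'\|^2+\log d\,\|f\|^2\leq C\,\Gamma(f,f).
\end{equation}
Pass to the limit in~\eqref{eq:Resolvent} and use (A3):
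\begin{equation}\label{eq:Split}
\Gamma^\Psi(f,f)-\Gamma(f,f)=-\sum_{x\in\Psi}\langle\nabla v',(A^x-A)\nabla v\rangle+O\big(d^{-1}\Gamma(f,f)\big).
\end{equation}
Near each $x\in\Psi$, we remove the pole by putting
\begin{equation*}
\phi_x:=v-f(x)a_x,\qquad\phi_x':=v'-f(x)a_x^x.
\end{equation*}
On $B(x,R)$ we have $L\phi_x=0$ and $L^x\phi_x'=(L^x-L^\Psi)v'$. The other targets are at distance at least $d/2$ from this ball. So (A2) gives
\begin{equation*}
R^2\|L^x\phi_x'\|^2_{\ell^2(B(x,R))}\leq CE_{x,R}(v').
\end{equation*}
Apply Lemma~\ref{lem:HoleFilling} to $L$ and to $L^x$, together with Corollary~\ref{cor:Potential}~(iii):
\begin{equation*}
\epsilon_x^2:=E_{x,1}(\phi_x)+E_{x,1}(\phi_x')\leq Cd^{-2\alpha}\big(E_{x,R}(v)+E_{x,R}(v')+f(x)^2\log d\big).
\end{equation*}
Since the targets are $d$-separated, $\sum_{x\in\Psi}(1+|e-x|/R)^{-4}\leq C$ for each edge $e$. Hence, by~\eqref{eq:Energies},
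\begin{equation*}
\sum_{x\in\Psi}\epsilon_x^2\leq Cd^{-2\alpha}\,\Gamma(f,f).
\end{equation*}
By (A2), $|\langle\nabla\psi',(A^x-A)\nabla\psi\rangle|\leq CE_{x,1}(\psi')^{1/2}E_{x,1}(\psi)^{1/2}$ for all $\psi,\psi'$. With~\eqref{eq:r}, this yields
\begin{equation*}
-\langle\nabla v',(A^x-A)\nabla v\rangle=r(x)f(x)^2+O\big(|f(x)|\epsilon_x+\epsilon_x^2\big).
\end{equation*}
By the Cauchy--Schwarz inequality and~\eqref{eq:Energies}, the sum of these errors over $\Psi$ is $O(d^{-\alpha}\Gamma(f,f))$. Inserting this in~\eqref{eq:Split} proves (c).
\end{proof}

\begin{remark}[Two targets]
Let $\mathcal R(x,y):=\sum_{n\geq0}\big(p_n(x,x)+p_n(y,y)-2p_n(x,y)\big)$. For distant sites, $\mathcal R(x,y)\asymp\log|x-y|$ by Proposition~\ref{prop:Heat} and Corollary~\ref{cor:Potential}~(iv). Taking $f=\delta_x-\delta_y$ in~\eqref{eq:Main}, we get
\begin{equation*}
\frac1{m(x)\,\Pbb_x(\tau_{\{y\}}<\tau_{\{x\}})}=\mathcal R(x,y)+r(x)+r(y)+O\big(|x-y|^{-\alpha}\log|x-y|\big).
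\end{equation*}
The first term is the analogue of the estimate of~\cite{PT17} for extensions of Gibbs-Markov maps.
\end{remark}

\subsection{Harmonic measure from infinity}

A particle coming from far away forgets its starting point, whatever the table. For random walks, this is a theorem of Spitzer~\cite{Spitzer}.

\begin{corollary}
For each finite non-empty $\Psi$, there are a probability $H_\Psi$ on $\Psi$ and a constant $C_\Psi$ such that, for all $x\in\Psi$ and $y\notin\Psi$,
\begin{equation*}
\big|\Pbb_y(\tau_\Psi<\infty,\ X_{\tau_\Psi}=x)-H_\Psi(x)\big|\leq C_\Psi\operatorname{dist}(y,\Psi)^{-\alpha/2}.
\end{equation*}
\end{corollary}

\begin{proof}
Let $b:\Psi\to\R$ and $h(y):=\Ebb_y(b(X_{\tau^0})\one_{\{\tau^0<\infty\}})$. By Proposition~\ref{prop:Exact}, $h=\lim G_z^\Psi N_\Psi(z)b$. The functions $N_\Psi(z)b$ converge to the neutral function $f:=N_\Psi b$. By Corollary~\ref{cor:Potential}~(ii), $h-v_f^\Psi$ is constant.

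In the series $v_f^\Psi(y)=\sum_np_n^\Psi f(y)$, the terms with $n<c\operatorname{dist}(y,\Psi)$ vanish. The others are $O(n^{-1-\alpha/2})$, uniformly in $y$. So $h$ has a limit at infinity, with the stated rate. For $b=1$ we have $f=0$ and $h=1$, which shows that $H_\Psi$ is a probability.
\end{proof}

\section{Limit laws}\label{sec:Laws}

\subsection{Return times and Birkhoff sums}

\begin{proof}[Proof of Theorem~\ref{thm:Laws}]
The estimate $\mathfrak a_n\asymp\log n$ is Corollary~\ref{cor:Potential}~(i). The function $mf$ is neutral, so Green-Kubo's series converges absolutely, with
\begin{equation*}
\sigma^2_{GK}(f)=2\Gamma(mf,mf)-\int f^2\dd\mu.
\end{equation*}
This number is non-negative, as it is the limit of $n^{-1}\|S_nf\|^2$.

\step{Return times}

By~\eqref{eq:Renewal} and Theorem~\ref{thm:Main}~(a),
\begin{equation*}
\sum_{n\geq0}z^n\,\Pbb_x(\tau_{\{x\}}>n)=\frac1{\lambda\,m(x)\big(G_z(x,x)+O(1)\big)}.
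\end{equation*}
Since $p_n\leq C/(n+1)$ and $\mathfrak a_n\to\infty$, the function $G_z(x,x)$ is slowly varying in $1/\lambda$, and equivalent to $\mathfrak a_n$ when $\lambda=1/n$. Karamata's Tauberian theorem for monotone sequences~\cite[XIII.5]{Feller} gives the tail of $\tau_{\{x\}}$.

\step{A Feynman--Kac formula}

Let $z:=1-1/n$ and $\mathfrak a:=\mathfrak a_n$. Let $N$ be independent of the trajectory, with $\Pbb(N=k)=\lambda z^k$. By Proposition~\ref{prop:Heat},
\begin{equation*}
\Ebb_x\big(|S_Nf-S_nf|+|S_Ng-S_ng|\big)\leq C_{f,g}\Big(\sum_{k<n}\lambda+\sum_{k\geq n}\frac{z^k}k\Big)=O(1).
\end{equation*}
So we may replace $n$ by $N$ in the Birkhoff sums. Fix $t\in\R$ and $s\geq0$, and take the weight
\begin{equation*}
w:=\exp\big(itf/\sqrt{\mathfrak a}-sg/\mathfrak a\big).
\end{equation*}
Let $u:=1-\lambda\sum_{k\geq0}z^k(wU)^k\one$ and $b:=\Pi u$. Then $|b|\leq2$, and
\begin{equation*}
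1-b(x)=\Ebb_x\exp\big(itS_Nf/\sqrt{\mathfrak a}-sS_Ng/\mathfrak a\big).
\end{equation*}
We have $u=z(1-w)+zwUu$, so $u=\sum_k(zwU)^kz(1-w)\in L^2(\mu)$. Lemma~\ref{lem:Balayage} gives $b=z(1-w)+wK^w(z)b$. By~\eqref{eq:Divergence}, this means that
\begin{equation}\label{eq:FK}
\big(\lambda m+L^w(z)\big)b=V(z-b),\qquad V:=m(w^{-1}-1).
\end{equation}

\step{Solution of the equation}

Let $S$ be a finite set containing $x$ and the supports of $f$ and $g$. As $n\to\infty$, $w$ tends to $1$, so each $A_j^w$ tends to $A_j$. By dominated convergence and (A2), the kernel $\Theta:=A^w(z)-A(z)$ satisfies
\begin{equation*}
|\Theta(e,e')|\leq o(1)\,(1+|e-x|+|e'-x|)^{-8}.
\end{equation*}
So~\eqref{eq:Coercive} also holds for $\lambda m+L^w(z)$ when $n$ is large. Its inverse $G_z^w$ exists, and $\nabla G_z^w\nabla^*$ is uniformly bounded on $\ell^2$. Moreover,
\begin{equation*}
G_z^w=G_z-G_z\nabla^*\big(\Theta-\Theta\,\nabla G_z^w\nabla^*\,\Theta\big)\nabla G_z.
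\end{equation*}
Since $|\nabla G_z\delta_y|\leq C$, we get $G_z^w=G_z+o(1)$ on $S\times S$. By Corollary~\ref{cor:Potential}, we can therefore write, on $S\times S$,
\begin{equation*}
G_z^w(y,y')=\mathfrak a+J(y,y'),\qquad J=O(1),\qquad\langle mf,J(mf)\rangle\to\Gamma(mf,mf).
\end{equation*}
Let $\psi$ be the restriction of $z-b$ to $S$. Equation~\eqref{eq:FK} becomes
\begin{equation*}
\psi=\kappa-J(V\psi),\qquad\kappa:=z-\mathfrak a\langle V,\psi\rangle.
\end{equation*}
Since $\psi$ is bounded and $V=O(\mathfrak a^{-1/2})$, the number $\kappa$ is bounded, and $\psi=\kappa-\kappa JV+O(\mathfrak a^{-1})$. Now
\begin{equation*}
V=m\Big(-\frac{itf}{\sqrt{\mathfrak a}}+\frac{sg}{\mathfrak a}-\frac{t^2f^2}{2\mathfrak a}\Big)+O(\mathfrak a^{-3/2}),
\end{equation*}
and $mf$ has zero sum. Hence
\begin{equation*}
\mathfrak a\langle V,\psi\rangle=\kappa\Big(s\int g\dd\mu-\frac{t^2}2\int f^2\dd\mu+t^2\,\Gamma(mf,mf)\Big)+o(1).
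\end{equation*}
Inserting this in the definition of $\kappa$, we conclude that
\begin{equation*}
1-b(x)=\kappa+o(1)\longrightarrow\Big(1+s\int g\dd\mu+\frac{t^2}2\sigma^2_{GK}(f)\Big)^{-1}.
\end{equation*}
This is the Fourier--Laplace transform of the announced limit.
\end{proof}

\subsection{Application to periodic gases}\label{subsec:Periodic}

Assume that the table is $\Z^2$-periodic, and take for sites the translates of one complete set of representatives of the scatterers. Then $m$ and $r$ are constant, and $L(z)$ is a convolution operator. Its symbol $\widehat L(z,k)$ is smooth and even in $k\in[-\pi,\pi]^2$, and vanishes at $k=0$. By~\eqref{eq:Coercive}, $\widehat L(1,k)\geq c|k|^2$. We have
\begin{equation*}
\sum_{n\geq0}z^n\,\Ebb_0(e^{ik\cdot X_n})=\frac m{\lambda m+\widehat L(z,k)}.
\end{equation*}
Differentiating twice at $k=0$ shows that $\widehat L(1,k)=\frac m2\,k\cdot\Sigma k+O(|k|^4)$, where $\Sigma$ is the asymptotic covariance matrix of $X_n/\sqrt n$. The classical evaluation of the potential kernel~\cite[Section~12]{Spitzer} then gives, as $x\to\infty$,
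\begin{equation*}
-a_0(x)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\frac{1-\cos(k\cdot x)}{\widehat L(1,k)}\dd k=\frac{\log|\Sigma^{-1/2}x|}{m\pi\sqrt{\det\Sigma}}+\text{const}+o(1).
\end{equation*}

Let $\Psi$ consist of a fixed number of sites, at mutual distances of order $t\to\infty$. By Theorem~\ref{thm:Main}, there is a constant $\kappa_0$, depending only on the table and its sites, such that for neutral $f$ on $\Psi$,
\begin{equation*}
\langle f,(I-P_\Psi)^{-1}f\rangle=-\sum_{x\neq y}f(x)f(y)\frac{\log|\Sigma^{-1/2}(x-y)|}{\pi\sqrt{\det\Sigma}}+\big(\kappa_0+o(1)\big)\|f\|^2.
\end{equation*}
In particular, for distinct $x,y\in\Psi$,
\begin{equation*}
P_\Psi(x,y)=\frac{\pi\sqrt{\det\Sigma}}{|\Psi|\log t}+O\Big(\frac1{\log^2t}\Big).
\end{equation*}
The leading term is the one found by Thomine~\cite{Thomine} for extensions of Gibbs-Markov maps. The previous formula also gives the next term, which depends on the shape of $\Psi$.

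\end{document}
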